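\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\z}{\mathbf z}
\newcommand{\q}{\mathbf q}
\newcommand{\Sc}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Ergodicity for the infinite hard-sphere gas]{Ergodicity for the infinite hard-sphere gas bounded by a typical wall}
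\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ergodic hypothesis for the Newtonian dynamics of infinitely many hard spheres in dimension $d\ge3$, at a fixed positive density. The gas fills a half-space and is reflected specularly by a periodic wall. We show that for a residual set of $C^1$ walls the flow is weakly mixing, hence ergodic, for the Gibbs state. The same walls work at all temperatures and all small activities.

The main step is a rigidity theorem for walls that reflect at random. An observable that does not feel the randomness of the wall is unchanged when spheres are added to the gas or removed from it, and is therefore constant. It follows that the gas with such a wall is mixing, although its bulk dynamics is deterministic. We then prove that no point of the wall is hit twice, which allows us to replace the random reflections by a fixed corrugation.
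\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is a gas of infinitely many hard spheres of unit mass and unit diameter, in dimension $d\ge3$. The centres lie in the half-space
\[
\Omega_h=\{q=(q',q_d)\in\R^{d-1}\times\R:\ q_d>h(q')\},
\]
where $h$ is periodic. A sphere moves with constant velocity until it touches another sphere or its centre reaches the wall $\partial\Omega_h$. Its velocity then changes according to
\begin{equation}\label{HS}\tag{HS}
\begin{cases}
v_i\mapsto v_i-\big((v_i-v_j)\cdot(q_i-q_j)\big)(q_i-q_j)&\text{if }|q_i-q_j|=1,\\
v_i\mapsto v_i-2(v_i\cdot n)\,n&\text{if }q_i\in\partial\Omega_h,
\end{cases}
\end{equation}
where $n$ is the inward unit normal. The equilibrium state is the Gibbs measure $\mu_{h,a}$ of activity $a>0$. Formally, it is the Poisson process on $\Omega_h\times\R^d$ with intensity
\[
aM(v)\,dq\,dv,\qquad M(v)=(2\pi)^{-d/2}e^{-|v|^2/2},
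\]
conditioned on the spheres not overlapping. Other temperatures reduce to this one by a rescaling of time. Alexander \cite{Ale} constructed the equilibrium dynamics of infinitely many hard spheres, and his method gives a flow $\Phi_t$ for \eqref{HS} which preserves $\mu_{h,a}$.

For finitely many spheres on a torus, ergodicity is the Boltzmann--Sinai hypothesis. Its proof was completed by Sim\'anyi \cite{Sim}, building on the theory of Sinai and Chernov \cite{SC87}. Boltzmann's hypothesis, however, concerns the thermodynamic limit, and the ergodicity of the infinite gas is a long-standing problem; see \cite{Sza,BGST} for the history. The classical results on infinite systems treat the ideal gas \cite{VS}, hard rods on the line \cite{Sin,AGL}, harmonic crystals \cite{LL}, independent particles among fixed scatterers \cite{GL}, and a single molecule in an ideal gas \cite{BPPSS,ET}. In each case, all but finitely many degrees of freedom move independently, possibly after a change of variables. For the infinite hard-sphere gas, Sinai and Chernov proved that the space-time entropy is positive at low density \cite{SC82}. Ergodic theorems for interacting gases are available when noise acts throughout the volume \cite{LO}, or when there are finitely many particles and the walls are stochastic \cite{GLP}. We know of no ergodicity theorem for infinitely many hard spheres in dimension three or higher, in any domain.

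Our main result is such a theorem for a typical wall. Fix $d\ge3$ and a period $L\ge10$. Let $\mathcal W$ be the set of $L\Z^{d-1}$-periodic $C^1$ functions $h$ with $\|h\|_\infty<1$, with the $C^1$ topology.

\begin{theorem}\label{main}
There exist $a_0=a_0(d,L)>0$ and a dense $G_\delta$ set $\mathcal G\subset\mathcal W$ such that, for every $h\in\mathcal G$ and every $0<a\le a_0$, the flow of \eqref{HS} is weakly mixing with respect to $\mu_{h,a}$. In particular, every measurable conserved quantity is almost surely constant, and for every $f\in L^1(\mu_{h,a})$,
\[
\lim_{T\to\infty}\frac1T\int_0^Tf(\Phi_tx)\,dt=\int f\,d\mu_{h,a}\qquad\text{for $\mu_{h,a}$-a.e. }x.
\]
\end{theorem}

The system in Theorem \ref{main} is deterministic, its collisions are the exact elastic ones, and no limit of small density is taken. The wall may be as close to a plane as one wishes in $C^1$.

We deduce Theorem \ref{main} from a result on explicit stochastic walls. Call $h\in\mathcal W$ \emph{peaked} if it is $C^2$ and attains its maximum at exactly one point per period cell, with nondegenerate Hessian there. The class of \emph{diffusing} reflection laws is introduced in Definition \ref{def:diff}. It contains Maxwell's law with any positive accommodation coefficient, and Knudsen's cosine law.

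\begin{theorem}\label{mixing}
Let $h$ be peaked and $0<a\le a_0$. Replace the specular reflection in \eqref{HS} by a diffusing reflection law, and let $P_t$ be the resulting Markov semigroup. Then, for all $f,\tilde f\in L^2(\mu_{h,a})$,
\[
\lim_{t\to\infty}\int f\,P_t\tilde f\,d\mu_{h,a}=\int f\,d\mu_{h,a}\int\tilde f\,d\mu_{h,a}.
\]
\end{theorem}

\subsection{The usual methods and their failure in infinite volume}
Ergodicity of finite hard-sphere systems is proved by Hopf's argument, which shows that an invariant function is constant along local stable and unstable manifolds. In the infinite gas, a local perturbation spreads to an unbounded number of spheres. Singular collisions come arbitrarily close to every trajectory in every time interval, and there is no known substitute for the local theory of \cite{SC87}.

Making the wall random does not immediately help. For a finite system with stochastic walls one can try to show that the transition probabilities have an absolutely continuous part. Here they do not: in any finite time, almost all of the gas has had no causal contact with the wall. For all one knows a priori, the bulk could carry conserved quantities which the wall never disturbs.

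There is a further obstacle in passing from random walls to deterministic ones. A finely corrugated mirror reflects a single ray approximately at random \cite{Fer,ABS}. But the mirror does not change, so two impacts at the same point are correlated. Such repetitions do occur for some corrugations. A wall made of small retroreflectors, for instance, sends a particle back to the point it came from.

\subsection{Adding and removing spheres}
To explain the proof of Theorem \ref{mixing}, let $F$ be a function which is conserved whatever the outcome of the random reflections. We show that
\begin{equation}\label{erase}
F(x\cup z)=F(x),
\end{equation}
where $x$ is a configuration of the gas and $z$ is an additional \emph{test sphere}. If $z$ is far away, then \eqref{erase} holds approximately, simply because $F$ is measurable. A fast test sphere can bounce from one summit of the wall to the next, forwards and backwards in time, without touching the gas. This does not change $F$, and at low density it takes the sphere arbitrarily far. Hence \eqref{erase} holds exactly for fast spheres near the summits.

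Next, suppose that a test sphere satisfies \eqref{erase} both before and after it hits another one. Then $F$ does not depend on the velocity of the second sphere, and therefore not on its position either. Chains of test spheres in contact carry this information from the wall into the gas. In the end $F$ is unchanged by the removal of any finite set of spheres, and the zero--one law for the Gibbs measure shows that it is constant.

The scheme of first proving invariance under a family of perturbations and then applying a tail zero--one law was used by Tolomeo \cite{Tol} for stochastic wave equations. For polynomial first integrals of finite systems, Smirnov \cite{Smi} passes symmetries from the wall to other spheres through collisions.

To prove Theorem \ref{main}, we approximate a diffusing wall by a random corrugation of small slope. As in Gallavotti's treatment of the Lorentz gas \cite{Gal}, the reflections are independent as long as no part of the corrugation is used twice. We exclude repetitions by using the convexity of the spheres. The argument ends with Baire's theorem, in the manner of \cite{Hal,KMS}.

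\subsection{Structure of the paper}
\begin{description}
\item[Section 2] We prove Theorem \ref{mixing}.
\begin{itemize}
\item[2.1--2.3.] We fix the setting, construct the dynamics, and reduce mixing to a rigidity theorem.
\item[2.4--2.6.] We prove \eqref{erase}, first at the wall and then inside the gas.
\item[2.7.] We apply the zero--one law.
\end{itemize}
\item[Section 3] We prove Theorem \ref{main}.
\begin{itemize}
\item[3.1--3.3.] We define the reflection law of a rough wall and show that it produces no repeated impacts.
\item[3.4--3.5.] We approximate this law by specular walls and carry out the category argument.
\end{itemize}
\end{description}

\subsection{Further remarks}
\begin{remark}
Theorem \ref{main} does not settle the problem for the gas in the whole space, nor for any prescribed specular wall such as the flat one. It gives no rate of convergence. The $C^1$ topology is essential to our proof, since the corrugations have small slope but large curvature.
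\end{remark}

\begin{remark}
In \eqref{HS} the wall acts on the centres of the spheres. In other words, it is an external potential which is zero in $\Omega_h$ and infinite outside. The condition $d\ge3$ is used because test spheres must go around obstacles while they travel along the wall.
\end{remark}

\section{Mixing for diffusing walls}

\subsection{Assumptions and definitions}
We work in the following setting.

\begin{assumption}\label{ass:wall}
The \emph{wall} $h$ is an $L\Z^{d-1}$-periodic Lipschitz function with $\|h\|_\infty<1$, which is $C^1$ on an open set of full measure. We write $\Omega=\Omega_h$.
\end{assumption}

\begin{assumption}
The activity satisfies $0<a\le a_0$, where $a_0|B(0,6)|\le e^{-1}$. One further condition on $a_0$, depending only on $d$ and $L$, is imposed in Lemma \ref{lem:road}.
\end{assumption}

\begin{assumption}
We are given a \emph{reflection law}. This is a measurable map $\Sc(p,v,\omega)$, where $p\in\partial\Omega$, $v\cdot n(p)<0$, and the \emph{mark} $\omega$ belongs to a standard probability space. For a.e.\ $p$, it sends $|v\cdot n|M(v)\,dv\,d\omega$ to the measure $|v\cdot n|M(v)\,dv$ on $\{v\cdot n>0\}$.
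\end{assumption}

\begin{definition}\label{def:diff}
A reflection law is \emph{diffusing} if the following holds for a.e.\ $p$. Whenever two bounded measurable functions satisfy $b^+(\Sc(p,v,\omega))=b^-(v)$ for a.e.\ $(v,\omega)$, they agree a.e.\ with one and the same function of $|v|$.
\end{definition}

\begin{example}
Specular reflection is a reflection law, but it is not diffusing. Under Maxwell's law, with some positive probability the outgoing velocity is drawn afresh with density proportional to $|v\cdot n|M(v)$. Then $b^+$ and $b^-$ must equal the same constant, so the law is diffusing. Knudsen's law draws only the direction afresh, and the same argument applies at each speed.
\end{example}

A \emph{configuration} $x$ is a set of spheres $z=(q,v)\in\overline\Omega\times\R^d$ whose centres have mutual distances at least $1$. Distances always refer to the centres. The \emph{vacant set} of $x$ is
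\[
V(x)=\{q\in\Omega:\dist(q,x)>1\}.
\]
The Gibbs measure $\mu=\mu_{h,a}$ is defined by the Georgii--Nguyen--Zessin equation
\begin{equation}\label{GNZ}
\int\sum_{z\in x}\Psi(x\setminus z,z)\,d\mu(x)=a\int\int_{V(x)\times\R^d}\Psi(x,z)M(v)\,dz\,d\mu(x),\qquad\Psi\ge0.
\end{equation}
A solution exists by compactness, and it is unique when $a|B(0,1)|<1$; see \cite[Theorem 1.1]{BL}. Being unique, $\mu$ is extremal, so its tail $\s$-algebra is trivial.

We record some consequences of \eqref{GNZ}. Inserting finitely many spheres at Lebesgue-typical vacant positions preserves $\mu$-null sets, and so does deleting finitely many spheres. The correlation functions are bounded by $a^mM^{\otimes m}$, so that
\begin{equation}\label{expmom}
\int\exp\Big(\sum_{z\in x}\psi(z)\Big)d\mu\le\exp\Big(a\int(e^{\psi}-1)M\,dz\Big),\qquad\psi\ge0.
\end{equation}
A \emph{chain} is a sequence of distinct centres with consecutive distances at most $6$. The same bound gives
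\begin{equation}\label{chains}
\mu(\text{a chain with $k$ steps starts in }B)\le a|B|e^{-k}.
\end{equation}

\begin{lemma}\label{lem:TV}
If $h_k\to h$ uniformly and $a_k\to a$, then the law under $\mu_{h_k,a_k}$ of the configuration in a bounded set $B$ converges in total variation to its law under $\mu_{h,a}$.
\end{lemma}

\begin{proof}
By \eqref{GNZ}, the density of this law at non-overlapping spheres $z_1,\dots,z_m$ in $B\cap\Omega$ is
\[
a^m\prod_iM(v_i)\cdot\mu\Big(\text{no centre lies in }B\cup\bigcup_i\overline B(q_i,1)\Big).
\]
The resulting uniform bound gives relative compactness for convergence on bounded local functions. Every limit point solves \eqref{GNZ}, so it equals $\mu_{h,a}$. The densities therefore converge a.e., and Scheff\'e's lemma applies.
\end{proof}

\subsection{The dynamics}
We follow \cite{Ale}, giving the details because we need bounds that are uniform in the wall. Each sphere carries its own sequence of independent marks, and uses a new mark at each impact on the wall.

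For an integer $R\ge2$, freeze the spheres outside the cube $(-R,R)^d$. Let the others move, with specular reflection at the frozen spheres and at the faces of the cube. If $N$ spheres move, this is a billiard in a bounded open subset of $\R^{dN}$, whose boundary lies in finitely many Lipschitz hypersurfaces. It is almost surely well defined, for the usual reason. Consider the finite \emph{flux measure} $|\mathbf v\cdot\mathbf n|M^{\otimes N}d\mathbf v\,dS$ on the boundary. By the area formula, the free flights which end tangentially, or at a point where the boundary is not $C^1$, form a null set, and free flight carries the outgoing flux measure to the incoming one. Reflection carries it back. So the collisions form a Markov chain which preserves the flux measure, and the flight times have infinite sum by Poincar\'e recurrence.

The suspension of this chain preserves the conditional Gibbs measure. We obtain a stationary Markov process $x^R_t$ with marginal $\mu$. Given $N$ and the frozen spheres, its collisions occur at a mean rate proportional to the flux measure.

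\begin{lemma}\label{lem:local}
For all $r,T>0$,
\[
\PP\big(x^R_t\text{ and }x^{R+1}_t\text{ differ in }B(0,r)\text{ for some }t\le T\big)\le CR^{-2},
\]
where $C$ depends only on $d,r,T$ and a bound on the Lipschitz constant of $h$.
\end{lemma}

\begin{proof}
Let $R$ be large, $u=\log R$ and $\tau=1/(2u)$. By the bound on the correlation functions, the mean number of moving spheres with initial speed above $u$ is at most $CR^de^{-u^2/4}$. The same holds for the mean number of collisions in $[0,T]$ which produce such a speed. By \eqref{chains} and stationarity, the probability that at some time $k\tau\le T$ a chain with $\lceil u^2\rceil$ steps starts in the cube is at most $CuR^de^{-u^2}$. Suppose that none of these events occurs, for either process.

During $[k\tau,(k+1)\tau]$ each sphere moves by at most $1/2$. So the clusters formed at time $k\tau$ by linking centres at distance at most $2$ do not interact during this interval. Put $A_k=\{|q|_\infty<R-1-k(2u^2+5)\}$. Suppose that at time $k\tau$ the two processes have the same spheres in $A_k$, with the same positions, velocities and unused marks. If a sphere visits $A_{k+1}$ during the interval in either process, then the $2$-neighbourhood of its cluster lies in $A_k$. The cluster is therefore the same in both processes and has the same evolution. We conclude by induction, since $B(0,r)\subset A_k$ for $k\le2Tu+1$.
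\end{proof}

By the Borel--Cantelli lemma, on every bounded region of space-time $x^R_t$ is eventually equal to a process $x_t$. This is a stationary Markov process with marginal $\mu$, and we denote its semigroup on $L^2(\mu)$ by $P_t$. For specular reflection we have $x_t=\Phi_tx_0$, where $\Phi_t$ is the measure-preserving flow of Theorem \ref{main}.

\subsection{The rigidity theorem}
For the rest of this section, $h$ is peaked and $\Sc$ is diffusing.

\begin{theorem}[Rigidity]\label{rigid}
If $f\in L^2(\mu)$ satisfies $\|P_1f\|_2=\|f\|_2$, then $f$ is constant.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mixing}]
Let $f$ have mean zero, and put $D=1-P_1^*P_1\ge0$. The norm $\|P_tf\|_2$ is nonincreasing, so
\[
\langle DP_tf,P_tf\rangle=\|P_tf\|_2^2-\|P_{t+1}f\|_2^2\longrightarrow0.
\]
Every weak limit point $f_\infty$ of $P_tf$ thus satisfies $\langle Df_\infty,f_\infty\rangle=0$. By Theorem \ref{rigid} it is constant, hence zero.
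\end{proof}

We turn to the proof of Theorem \ref{rigid}. Its hypothesis says that $f(x_1)$ is almost surely a function of $x_0$. This property survives taking real and imaginary parts and composing with $\tanh$, so we may assume that $f$ is real and $|f|\le1$. Let $F_t=P_{1-t}f$, in a jointly measurable version bounded by $1$. By the Markov property,
\begin{equation}\label{conserved}
F_t(x_t)=f(x_1)\quad\text{a.s., for every }t\in[0,1].
\end{equation}
It suffices to show that $F_t$ is constant for some $t$.

\subsection{Test spheres}
For a realisation of $(x_t)_{0\le t\le1}$ and $m\ge0$, consider the open set
\[
\D_m=\big\{(t,\z)=(t,z_1,\dots,z_m):\ 0<t<1,\ q_i\in V(x_t),\ |q_i-q_j|>1\text{ for }i\ne j\big\}.
\]
On it we define
\[
g_m(t,\z)=F_t(x_t\cup\z).
\]
A \emph{flight} is a maximal segment of free motion of $z_1,\dots,z_m$ inside $\D_m$.

\begin{lemma}\label{lem:flight}
Almost surely, the following holds for every $m$. Along a.e.\ flight, $g_m$ is a.e.\ equal to a constant, which we call the \emph{value} of the flight. The value is preserved at a.e.\ collision between two test spheres. It is also preserved at a.e.\ impact of a test sphere on the wall, for a.e.\ mark.
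\end{lemma}

\begin{proof}
Fix $t<s$. By \eqref{conserved}, $F_t(y)=F_s(y_{s-t})$ for $\mu$-a.e.\ $y$ and a.e.\ choice of marks. By \eqref{GNZ}, this applies to $y=x_t\cup\z$ for a.e.\ $\z$. Let $\z$ evolve on its own from time $t$ to a state $\z_s$ at time $s$. If the test spheres stay at distance greater than $1$ from the gas, then the evolution of the union is the union of the two evolutions. Indeed, this is true for $x^R$ when $R$ is large. Hence $g_m(t,\z)=g_m(s,\z_s)$. The lemma follows by Fubini's theorem, since the flights ending in a transversal collision are parametrised by the data of that collision in a way that preserves null sets.
\end{proof}

In particular, in the sense of distributions on $\D_m$,
\begin{equation}\label{liouville}
\Big(\partial_t+\sum_iv_i\cdot\nabla_{q_i}\Big)g_m=0.
\end{equation}
From now on, ``$g_{m+1}=g_m$'' means that $g_{m+1}(t,\z,z)=g_m(t,\z)$.

\begin{lemma}\label{lem:kick}
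Let $(t,\z)\in\D_m$. Let $z^*=(q^*,v^*)$ satisfy $q^*\in V(x_t)$, $|q^*-q_i|>1$ for $i<m$, and
\[
|q^*-q_m|=1,\qquad(v^*-v_m)\cdot(q^*-q_m)=0.
\]
Suppose that $g_{m+1}=g_m$ at a.e.\ point of $\D_{m+1}$ near $(t,\z,z^*)$. Then $\nabla_{z_m}g_m=0$ near $(t,\z)$.
\end{lemma}

\begin{proof}
Consider the collisions between the last two spheres which are close to the grazing contact $(t,\z,z^*)$. Such a collision replaces $v_m$ by $v_m+s\nu$, where $\nu=q_m-q^*$ and $s=(v^*-v_m)\cdot\nu>0$. With the first $m$ spheres fixed, varying the last sphere makes $s\nu$ fill an open truncated cone with vertex $0$.

The value of $g_{m+1}$ is the same before and after the collision, and on both sides it equals the value of $g_m$. So near $(t,\z)$ the function $g_m$ is invariant under translation of $v_m$ by a.e.\ vector in the cone. Thus $\nabla_{v_m}g_m=0$ there. Applying $\nabla_{v_m}$ to \eqref{liouville} gives $\nabla_{q_m}g_m=0$.
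\end{proof}

\subsection{Sending a test sphere to infinity}
Translate the coordinates so that $-2<h\le0=h(0)$. The points of $L\Z^{d-1}\times\{0\}$ are the \emph{summits}. Let $\mathbb L=L\Z e_1+L\Z e_2$. A summit $o\in\mathbb L$ is \emph{good} if no centre of $x_t$ enters $\overline B(o,4L)$ during $[0,1]$, and \emph{bad} otherwise. The influence of a test sphere near $o$ is measured by
\[
\Delta_o=\sum_{m\ge0}2^{-m}\int_{\D_{m+1}}\big|g_{m+1}(t,\z,z)-g_m(t,\z)\big|\,M(q-o)M(v)\prod_{i\le m}M(q_i)M(v_i)\,dt\,d\z\,dz.
\]

\begin{definition}
A \emph{road} is an infinite set $\mathcal R\subset\mathbb L$ of good summits, connected by nearest-neighbour steps, with $\inf_{o\in\mathcal R}\Delta_o=0$.
\end{definition}

\begin{lemma}\label{lem:road}
If $a_0=a_0(d,L)$ is small enough, then almost surely the good summits have a unique infinite cluster $\mathcal C$, and $\mathcal C$ contains a road outside any given bounded set.
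\end{lemma}

\begin{proof}
Let $\chi_o$ be the indicator function of $B(o,4L+1)$. If $o$ is bad, then some sphere either stays in this ball throughout $[0,1]$ or travels a distance $1$ inside it. Hence
\[
\int_0^1\sum_{z\in x_t}(1+|v|)\chi_o(q)\,dt\ge1.
\]
The balls have bounded overlap. By Jensen's inequality, stationarity and \eqref{expmom}, for every finite $A\subset\mathbb L$ and $\lambda>0$,
\[
\PP(\text{all summits in $A$ are bad})\le\exp\big(-\lambda|A|+aC(d,L,\lambda)|A|\big).
\]
Choose $\lambda$ large and then $a_0$ small, so that the right-hand side is at most $100^{-|A|}$. The Peierls argument in the plane then shows that there is a unique infinite good cluster $\mathcal C$. It also shows that $\PP(\dist(o,\mathcal C)>r)\to0$ as $r\to\infty$, uniformly in $o\in\mathbb L$.

Next we check that $\E\Delta_o\to0$ as $o\to\infty$. By dominated convergence we may fix $t$ and $m$. Consider the images of the measure in $\E\Delta_o$ under the maps to $x_t\cup\z\cup z$ and to $x_t\cup\z$. By \eqref{GNZ}, they have densities with respect to $\mu$ which are bounded uniformly in $o$, because $\sum_{z\in x}M(q-o)\le C$ for every configuration. So we may replace $F_t$ by a bounded local function which is close to it in $L^1(\mu)$. For a local function the claim is clear.

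Choose $o_k\to\infty$ so fast that $\sum_k\E\Delta_{o_k+o}<\infty$ for every $o\in\mathbb L$. By Fatou's lemma, almost surely there is an $r$ such that $\dist(o_k,\mathcal C)\le r$ for infinitely many $k$. So $\mathcal C$ contains a sequence tending to infinity along which $\Delta_o\to0$. Removing a finite set splits $\mathcal C$ into finitely many components. One of them contains infinitely many terms of this sequence, and is a road.
\end{proof}

Fix a realisation for which Lemmas \ref{lem:flight} and \ref{lem:road} hold. Since $h$ is peaked, we can choose $\eps_0<1/10$ such that for $0<\eps\le\eps_0$,
\[
\{h\ge-\eps\}=K_\eps+L\Z^{d-1}.
\]
Here $K_\eps\subset B(0,\frac1{10d})$ is a convex body with $0$ in its interior, and $\nabla h\ne0$ on $K_\eps\setminus\{0\}$. The \emph{cap} of a summit $o$ is
\[
\Sigma_o=\{p\in\partial\Omega:\ |p-o|<1,\ -\eps_0<p_d<0\}.
\]
It is connected, because $d\ge3$. Given a road $\mathcal R$, let $\mathcal R^+$ be the set of summits within distance $2L$ of $\mathcal R$. Let $Z$ be the union of the edges of the lattice of summits which have an endpoint in $\mathcal R^+$.

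\begin{lemma}\label{lem:hop}
Let $(t_1,\z_1)\in\D_m$, with all centres at distance greater than $2$ from $Z$. Then there are $u_0$ and a neighbourhood $\mathcal N$ of $(t_1,\z_1)$ with the following property. For a.e.\ $(t,\z)\in\mathcal N$, a.e.\ $p\in\bigcup_{o\in\mathcal R^+}\Sigma_o$ and a.e.\ $v$ with $|v|\ge u_0$, the flight of $m+1$ spheres which starts or ends at $(t,\z,(p,v))$ has value $g_m(t,\z)$.
\end{lemma}

\begin{proof}
Choose an open interval $I\ni t_1$ such that the free motions passing close to $(t_1,\z_1)$ stay in $\D_m$, at distance greater than $2$ from $Z$, throughout $I$. Let $\mathcal N$ be the union of these motions, and put $u_0=10L/|I|$. Fix a typical such motion and let $c$ be its value. During $I$, one more sphere can move within distance $1$ of $Z$ without touching these $m$ spheres or the gas.

Let $b^\pm(t,p,v)$ be the value of the flight in which this additional sphere leaves or reaches $p$ at time $t$ with velocity $v$. By Lemma \ref{lem:flight} and Definition \ref{def:diff}, both functions agree a.e.\ with one function of $(t,p,|v|)$. Fix a typical speed $u\ge u_0$ and call this function $b(t,p)$.

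\emph{Step 1: every point of a cap sees a neighbouring cap.} Take the summit $0$, and let $p=(y,-\eps)$ with $y\in\partial K_\eps$. Let $\nu$ be the outward normal of $K_\eps$ at $y$. Choose $w\in\{\pm e_1,\dots,\pm e_{d-1}\}$ with $\nu\cdot w\ge d^{-1/2}$, and let $\tilde y$ be the point of $K_\eps+Lw$ closest to $y$. Then $\nu\cdot(\tilde y-y)>0$. So the open horizontal segment from $p$ to $\tilde p=(\tilde y,-\eps)$ lies in $\Omega$ and is transversal to the wall at both ends. The same is true of all segments between small neighbourhoods $U\ni p$ and $\tilde U\ni\tilde p$ in the wall. For a cap of $\mathcal R^+$, these segments stay within distance $1$ of $Z$.

\emph{Step 2: $b$ is constant.} For $p\in U$ and $\tilde p\in\tilde U$, put $\tau=|p-\tilde p|/u$. Flying to $\tilde p$ and back gives
\[
b(t,p)=b(t+\tau,\tilde p)=b(t+2\tau,p)
\]
for a.e.\ $(t,p,\tilde p)$, where each equality holds when the times in it belong to $I$. The map $\tilde p\mapsto\tau$ has no critical point, because the segments are almost horizontal and the wall is a graph. So for a.e.\ $p$ the function $b(\cdot,p)$ is invariant under a set of shifts of positive measure, all smaller than $|I|/3$. By Steinhaus' theorem it is a.e.\ constant on $I$. The same holds for $b(\cdot,\tilde p)$, and hence $b$ is a.e.\ constant on $I\times(U\cup\tilde U)$.

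The caps are connected, and every direction $w$ occurs in Step 1 for some $p$. Since $\mathcal R^+$ is connected, $b$ is a.e.\ equal to a single constant $c'$ on $I\times\bigcup_{o\in\mathcal R^+}\Sigma_o$.

\emph{Step 3: $c'=c$.} The constant $c'$ depends on $u$ and on the motion of the $m$ spheres. It equals $g_{m+1}$ whenever the last sphere is on a short flight out of $\Sigma_o$, for any $o\in\mathcal R$. By periodicity, $\Delta_o$ is therefore bounded below by an integral of $|c'-c|$ over speeds and motions, against a strictly positive weight which does not depend on $o\in\mathcal R$. Since $\inf_{\mathcal R}\Delta_o=0$, we obtain $c'=c$ a.e.
\end{proof}

\subsection{From the wall into the gas}
Fix $t_0\in(0,1)$.

\begin{definition}
Let $\q=(q_1,\dots,q_m)$ be points of $V(x_{t_0})$ with mutual distances at least $1$. Consider the set of all $(t,\z')\in\D_m$, with arbitrary velocities, such that $(t,\q')$ lies in a given neighbourhood of $(t_0,\q)$. We call $\q$ \emph{free} if $\nabla_{z_m}g_m=0$ on some set of this form. We call $\q$ \emph{erasable} if $g_m=g_{m-1}$ a.e.\ on some set of this form.
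\end{definition}

The purpose of this subsection is the following statement.

\begin{proposition}\label{prop:erase}
If $\bar q$ can be joined in $V(x_{t_0})$ to $o+3e_d$ for some $o\in\mathcal C$, then $(\bar q)$ is erasable.
\end{proposition}

Let $\Gamma$ be a polygonal path in $V(x_{t_0})$ from $o+3e_d$ to $\bar q$. Choose a road $\mathcal R\subset\mathcal C$ at distance greater than $10L$ from $\Gamma$, and move the origin to one of its summits. Put $\hat e=(e_1+e_2)/\sqrt2$. We define a $2$-Lipschitz path $\gamma:[0,\bar\s]\to V(x_{t_0})$ ending at $\bar q$. It starts with the gently rising \emph{ramp}
\[
\gamma(\s)=(3+\s)\hat e+\Big(1-\frac{3-\s}4\,\eps_0\Big)e_d,\qquad0\le\s\le2.
\]
It then rises vertically to height $3$. At that height it goes to $3e_d$ and follows edges of $\mathcal C$ to $o+3e_d$. Finally it follows $\Gamma$. By construction,
\begin{equation}\label{pathfacts}
\dist(\gamma(\s),Z)>2\ \text{ for all }\s,\qquad|\gamma(\s)-\gamma(0)|>1\ \text{ for }\s\ge2.
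\end{equation}

Call a sequence $\bar\s\ge\s_1>\dots>\s_m>0$ \emph{admissible} if
\[
|\gamma(\s)-\gamma(\s_i)|>1\qquad\text{whenever }i<m\text{ and }0\le\s<\s_{i+1}.
\]
The points $q_i=\gamma(\s_i)$ then have mutual distances at least $1$, and only consecutive ones can be at distance exactly $1$. Decreasing $\s_m$ preserves admissibility. We call the sequence free or erasable if $\q$ is.

\begin{lemma}\label{lem:ramp}
An admissible sequence with $\s_m\le2$ is erasable.
\end{lemma}

\begin{proof}
Let $(t,\z')\in\D_m$ with $(t,\q')$ close to $(t_0,\q)$. The point $q^*=q'_m-e_d$ has height $-\eps$ for some $\eps\in(0,\eps_0)$. The line through $q^*$ in the direction $\hat e$ passes over the interiors of $K_\eps$ and of $K_\eps+L(e_1+e_2)$. So it contains a chord $[p_0,p_1]\ni q^*$ of $\Omega$ which joins the corresponding two caps and is transversal to both.

The centres $q'_i$ with $i<m$ are at distance greater than $1$ from this chord. Indeed, each of them is either higher than $q_m'$ or close to $\Gamma$.

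\emph{The sequence is free.} By \eqref{pathfacts}, Lemma \ref{lem:hop} applies at $(t,\z')$. Put $v^*=v'_m+u\hat e$ with $u$ large, and $z^*=(q^*,v^*)$. Take a point of $\D_{m+1}$ near $(t,\z',z^*)$. Under free motion the distance between the last two spheres is a convex function of time, so it is nondecreasing in at least one direction of time. In that direction the last sphere stays close to the chord and reaches one of the two caps in time $O(1/u)$, with no collision. Lemma \ref{lem:hop} gives $g_{m+1}=g_m$ at a.e.\ such point. By Lemma \ref{lem:kick}, $\nabla_{z_m}g_m=0$ near $(t,\z')$.

\emph{The sequence is erasable.} The segment from $q'_m$ to $p_0$ lies above the chord. So it lies in $\Omega$, apart from its endpoint, and is transversal to the wall at $p_0$. If $q_i$, with $i<m$, is on the ramp or on the vertical part of $\gamma$, then $(q'_i-q'_m)\cdot(p_0-q'_m)<0$. The distance to $q_i'$ therefore increases along the segment. The other centres are at distance greater than $1$ from the segment as well.

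Since the sequence is free, we may change $v'_m$ without changing $g_m$. Choose it very large and aimed close to $p_0$. The last sphere then reaches the cap almost at once, with no collision. Lemma \ref{lem:hop}, applied to the first $m-1$ spheres, gives $g_m=g_{m-1}$ a.e.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:erase}]
We show by induction on $k\ge4$ that every admissible sequence with $\s_m\le k/2$, of any length $m$, is erasable. The proposition is the case of the sequence $(\bar\s)$. Lemma \ref{lem:ramp} covers $k=4$. Assume the claim for $k$, and let $2<\s_m\le(k+1)/2$.

Take $\s\in[2,\s_m]$. By \eqref{pathfacts}, there is a smallest $\s^*$ with $|\gamma(\s^*)-\gamma(\s)|=1$, and $0<\s^*\le\s-\frac12$. The sequence $(\s_1,\dots,\s_{m-1},\s,\s^*)$ is admissible, so it is erasable by the induction hypothesis. At each nearby point $(t,\z')\in\D_m$, apply Lemma \ref{lem:kick} with
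\[
q^*=q'_m+\gamma(\s^*)-\gamma(\s),\qquad v^*=v'_m.
\]
This shows that $(\s_1,\dots,\s_{m-1},\s)$ is free.

By compactness there is $r\in(0,\frac12)$ with the following property. When $(t,q'_1,\dots,q'_{m-1})$ is close to $(t_0,q_1,\dots,q_{m-1})$, we have $\nabla_{z_m}g_m=0$ wherever $q'_m$ is within distance $r$ of $\gamma([2,\s_m])$. For small $r$, the only sphere that can restrict $q'_m$ in $B(q_m,r)$ is the one with index $m-1$, and the set $B(q_m,r)\setminus\overline B(q'_{m-1},1)$ is connected. Fix $\s'<\s_m$ close to $\s_m$. The point $\gamma(\s')$ lies in this set, and $\gamma([2,\s'])$ is at distance greater than $1$ from all $q'_i$ with $i<m$, provided these are close enough to the $q_i$.

Consequently $g_m$ takes the same value for $q'_m$ near $q_m$ as for $q'_m$ near $\gamma(2)$. By Lemma \ref{lem:ramp}, that value is $g_{m-1}$.
\end{proof}

\subsection{Proof of the rigidity theorem}
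It remains to reach the spheres which are enclosed by other spheres. We use two elementary facts.

\begin{enumerate}
\item[(a)] Suppose that $\Omega=V_1\cup V_2$ with $V_1,V_2$ open. If two points can be joined in $V_1$ and also in $V_2$, then they can be joined in $V_1\cap V_2$. This follows from the Mayer--Vietoris sequence, since $\Omega$ is contractible.
\item[(b)] Let $\Lambda\subset\Omega$ be compact and path connected. Let $y\subset x$ consist of the spheres on chains that start within distance $6$ of $\Lambda$. By \eqref{chains}, $y$ is finite for every $\Lambda$, for $\mu$-a.e.\ $x$. Moreover $\Lambda$ and the centres of $y$ lie in one component of $V(x\setminus y)$. Indeed, two points of $\Omega$ at distance at most $6$ are joined by going up by $2$, across, and down by $2$. This path stays within distance $5$ of the two points, whereas $x\setminus y$ is at distance greater than $6$ from $\Lambda$ and from $y$.
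\end{enumerate}

For $y'\subset y$ we have $\Omega=V(y')\cup V(x\setminus y)$, and $V(y')$ has exactly one unbounded component. So (a) and (b) give:
\begin{enumerate}
\item[(c)] Take two points, each of which lies in $\Lambda$ or is a centre of $y$. If both belong to the unbounded component of $V(y')$, then they can be joined in $V((x\setminus y)\cup y')$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{rigid}]
By (c) with $y'=y$, the set $V(x)$ has at most one unbounded component, for $\mu$-a.e.\ $x$. The set $V(x_t)$ has an unbounded component containing $\mathcal C+3e_d$. So there is almost surely exactly one, and we denote it by $V_\infty(x)$.

By Proposition \ref{prop:erase}, a countable covering and Fubini's theorem, there is $t\in(0,1)$ such that $F_t(x\cup z)=F_t(x)$ for a.e.\ $(x,z)$ with $q\in V_\infty(x)$. By \eqref{GNZ}, for $\mu$-a.e.\ $x$,
\begin{equation}\label{delete}
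F_t(x)=F_t(x\setminus z)\qquad\text{for every }z\in x\text{ with }q\in V_\infty(x\setminus z).
\end{equation}
The same holds for every configuration obtained from $x$ by deleting finitely many spheres.

Let $B$ be a ball. Choose $\Lambda$ as in (b), containing all centres of $x$ in $B$ and a point $q_0\in V_\infty(x)$. Let $y''\subset y$ be nonempty, let $z=(q,v)$ be a highest sphere in $y''$, and put $y'=y''\setminus z$. The vertical half-line above $q$ lies in $V(y')$. So $q$ and $q_0$ both belong to the unbounded component of $V(y')$. By (c), $q\in V_\infty((x\setminus y)\cup y')$, and \eqref{delete} allows us to delete $z$. By induction,
\[
F_t\big((x\setminus y)\cup y''\big)=F_t(x\setminus y)\qquad\text{for all }y''\subset y.
\]
In particular, $F_t(x)$ does not change when all spheres in $B$ are deleted. Thus $F_t$ is tail measurable, and so constant. By \eqref{conserved}, $f$ is constant too.
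\end{proof}

\section{The deterministic gas}

\subsection{A monotone quantity}
We need the dual form of the familiar monotonicity for semi-dispersing billiards \cite{SC87}. Consider a billiard trajectory in a Euclidean space, with finitely many transversal reflections. Suppose that near each of them the outgoing velocity is a smooth function $\Sc(q,v)$ with $|\Sc(q,v)|=|v|$. Let $\Theta_t(q,v)$ be smooth functions, defined near the trajectory, which are constant along all nearby trajectories. Along the trajectory, put
\[
\zeta=\nabla_q\Theta_t,\qquad\eta=\nabla_v\Theta_t,\qquad Q=\zeta\cdot\eta.
\]
During free flight $\dot\zeta=0$ and $\dot\eta=-\zeta$, so
\begin{equation}\label{Qfree}
\dot Q=-|\zeta|^2.
\end{equation}
At a reflection we have $\Theta_-(q+sv,v)=\Theta_+(q+s\Sc(q,v),\Sc(q,v))$ for $q$ on the boundary and small $s$. Differentiating in $s$, in $v$, and along a tangent vector $w$ gives
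\begin{equation}\label{jump}
\zeta^-\cdot v^-=\zeta^+\cdot v^+,\qquad\eta^-=(\partial_v\Sc)^T\eta^+,\qquad(\zeta^--\zeta^+)\cdot w=\eta^+\cdot\partial_w\Sc.
\end{equation}

\begin{lemma}\label{lem:convex}
At a specular reflection on a convex obstacle, $Q^+\le Q^-$. If the obstacle has positive definite curvature, equality forces $\eta^+$ to be parallel to $v^+$.
\end{lemma}

\begin{proof}
Write $\eta^+=\lambda v^++w$ with $w$ tangent. By \eqref{jump}, $\eta^-=\lambda v^-+w$. Since $v^+\cdot\partial_w\Sc=0$, we get
\[
Q^--Q^+=(\zeta^--\zeta^+)\cdot w=w\cdot\partial_w\Sc=2|v^-\cdot n|\;w\cdot\partial_wn.
\]
The last factor is the second fundamental form of the obstacle, evaluated at $w$.
\end{proof}

\subsection{The reflection law of a rough wall}
Let $h\in\mathcal W$ be smooth and peaked. For $\kappa>0$, put
\[
\phi(y)=-\kappa\dist(y,\Z^{d-1})^2,\qquad y\in\R^{d-1}.
\]
This function has Lipschitz constant at most $\kappa\sqrt d$. For $p\in\partial\Omega_h$, let $\xi=\nabla h(p')$, and consider a point particle in the domain
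\begin{equation}\label{cell}
\{(y,y_d):\ y_d>\xi\cdot y+\phi(y)\},
\end{equation}
with specular reflection. Suppose that it crosses the plane $y_d=\xi\cdot y$ from above with velocity $v$, at $y=\omega\in\R^{d-1}/\Z^{d-1}$. We define $\Sc_\kappa(p,v,\omega)$ to be its velocity when it returns to this plane. The mark $\omega$ is uniformly distributed. This is a random reflection of the type studied in \cite{Fer}.

The layer below the plane has finite volume per period. By Poincar\'e recurrence, for a.e.\ $(v,\omega)$ the particle leaves it after finitely many transversal reflections at smooth points, and the map from entry to exit preserves the flux measure. We call such triples $(p,v,\omega)$ \emph{regular}. Thus $\Sc_\kappa$ is a reflection law. It preserves the speed and is smooth near regular triples.

\begin{lemma}\label{lem:rough}
At every regular triple, the range of $\partial_\omega\Sc_\kappa$ is the orthogonal complement of $\Sc_\kappa$. Moreover, $\Sc_\kappa$ is diffusing.
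\end{lemma}

\begin{proof}
Suppose that $\eta_0$ is orthogonal to the range. Let $\Theta$ be the scalar product of $\eta_0$ with the exit velocity. Then $\zeta=0$ both before the first reflection and after the last one. By \eqref{Qfree} and Lemma \ref{lem:convex}, $Q$ is nonincreasing, so it vanishes throughout. The boundary of \eqref{cell} consists of pieces of strictly convex paraboloids. By the equality case at the last reflection, $\eta_0$ is parallel to $\Sc_\kappa$. This proves the first claim.

Fix $p$, a speed, and an incoming velocity $v_0$ of that speed. For $\omega$ near $0$ and $v$ near $v_0$ there is exactly one reflection, on the paraboloid $y_d=\xi\cdot y-\kappa|y|^2$. At $\omega=0$ it is the specular reflection in the plane, and the first claim holds there too, with the same proof. So, on the sphere of this speed, there are neighbourhoods $A$ of $v_0$ and $A'$ of its mirror image with the following property. For $v\in A$, the law of $\Sc_\kappa(p,v,\cdot)$ dominates a positive multiple of the surface measure on $A'$.

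If $b^\pm$ are as in Definition \ref{def:diff}, it follows for a.e.\ speed that $b^-|_A$ and $b^+|_{A'}$ are a.e.\ equal to the same constant. The open hemispheres are connected, so this constant depends only on the speed.
\end{proof}

\subsection{No point of the wall is hit twice}
Consider the process $x^R_t$ with wall $h$ and law $\Sc_\kappa$. Almost surely its trajectory is \emph{regular}: all collisions are transversal, no two occur at the same time, and all impacts on the wall occur at regular triples.

\begin{proposition}\label{prop:norepeat}
Almost surely, the points of impact of $x^R_t$ on the wall are pairwise distinct modulo $L\Z^{d-1}$. Each of them has an absolutely continuous law.
\end{proposition}

\begin{proof}
Condition on the frozen spheres and on the number of moving ones. Let $t_j$ and $p_j$ be the time and the point of the $j$-th impact on the wall. The state just after time $t_k$ has a law which is absolutely continuous with respect to the flux measure. This gives the second claim. The marks used afterwards are independent of this state and uniformly distributed.

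Suppose that, for some $k<l$, the difference $p_l-p_k$ equals a given lattice vector with positive probability. Near a regular trajectory, $e_1\cdot(p_l-p_k)$ is a smooth function of the state just after $t_k$ and of the marks used in between. It is constant on a set of positive measure, so its differential vanishes along some regular trajectory. We show that this is impossible.

With the marks fixed, let $\Theta_t$ be $e_1\cdot p_l$, as a function of all positions and velocities at time $t\in(t_k,t_l)$. Collisions between spheres, with frozen spheres and with the faces of the cube are specular reflections on convex obstacles in $\R^{dN}$. By Lemma \ref{lem:convex}, they do not increase $Q$.

Consider an impact of sphere $i$ on the wall at a time in $(t_k,t_l)$. The derivative with respect to its mark vanishes, that is, $(\partial_\omega\Sc_\kappa)^T\eta_i^+=0$. By Lemma \ref{lem:rough}, $\eta_i^+=\lambda v_i^+$ for some $\lambda$. We apply \eqref{jump} to the variables of sphere $i$. Since $\Sc_\kappa$ preserves the speed, we have $(\partial_v\Sc_\kappa)^Tv_i^+=v_i^-$. Hence $\eta_i^-=\lambda v_i^-$, and $\zeta_i^-\cdot\eta_i^-=\zeta_i^+\cdot\eta_i^+$. The components of $\zeta$ and $\eta$ belonging to the other spheres do not change. So $Q$ is continuous at this impact.

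Thus $Q$ is nonincreasing on $(t_k,t_l)$. As $t\uparrow t_l$ we have $\eta\to0$, while $\zeta\ne0$ on the last flight. By \eqref{Qfree}, $Q>0$ on that flight. Therefore $Q(t_k+)>0$, and in particular $\eta(t_k+)\ne0$. But $\eta(t_k+)$ is the derivative of $e_1\cdot(p_l-p_k)$ with respect to the velocities just after $t_k$, which vanishes by assumption.
\end{proof}

\subsection{Approximation by specular walls}
An \emph{observable} is a function
\[
f(x)=\exp\Big(-\sum_{z\in x}\psi(z)\Big),\qquad0\le\psi\in C_c(\R^{2d}).
\]
For observables $f,\tilde f$, let $\Cov_{h,a}(t;f,\tilde f)$ be the covariance of $f$ and $\tilde f\circ\Phi_t$ under $\mu_{h,a}$, for specular reflection. Let $\Cov^\kappa_{h,a}(t;f,\tilde f)$ be the covariance of $f(x_0)$ and $\tilde f(x_t)$ for the law $\Sc_\kappa$.

\begin{lemma}\label{lem:cont}
Let $h_k$ and $h_\infty$ satisfy Assumption \ref{ass:wall}, with uniformly bounded Lipschitz constants. Suppose that $h_k\to h_\infty$ uniformly, and locally in $C^1$ on an open set of full measure. If $a_k\to a$, then $\Cov_{h_k,a_k}(t;f,\tilde f)\to\Cov_{h_\infty,a}(t;f,\tilde f)$.
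\end{lemma}

\begin{proof}
By Lemma \ref{lem:local}, it suffices to treat the dynamics in a fixed cube. For a.e.\ initial state, the trajectory for $h_\infty$ has finitely many collisions up to time $t$, and none at time $t$. They are transversal and occur at distinct times, and the impacts on the wall lie over the given open set. By induction on the collisions, the states at time $t$ for $h_k$ converge to the state for $h_\infty$. We conclude by Lemma \ref{lem:TV} and dominated convergence.
\end{proof}

\begin{proposition}\label{prop:approx}
Let $h\in\mathcal W$ be smooth and peaked, and let $\kappa,\eps>0$. Given finitely many quadruples $(a,t,f,\tilde f)$, there is a smooth $\tilde h\in\mathcal W$ with
\[
\|\tilde h-h\|_\infty<\eps,\qquad\|\nabla\tilde h-\nabla h\|_\infty\le2\kappa\sqrt d,
\]
such that $|\Cov_{\tilde h,a}(t;f,\tilde f)-\Cov^\kappa_{h,a}(t;f,\tilde f)|<\eps$ for each of them.
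\end{proposition}

\begin{proof}
Divide $[0,L)^{d-1}$ into cubes $J$ of side $L/k$. Let $\theta_J$ be independent shifts, uniform in $\R^{d-1}/\Z^{d-1}$. For small $\delta$, take $\chi_J\in C_c^\infty(J;[0,1])$ equal to $1$ at distance at least $\sqrt\delta$ from $\partial J$, with $|\nabla\chi_J|\le C\delta^{-1/2}$. Define a random wall by
\[
h_\delta(y)=h(y)+\delta\sum_J\chi_J(y)\,\phi(y/\delta+\theta_J),\qquad y\in[0,L)^{d-1},
\]
extended periodically. It satisfies Assumption \ref{ass:wall}. Uniformly in the shifts, as $\delta\to0$,
\[
0\le h-h_\delta\le\kappa d\delta,\qquad\|\nabla h_\delta-\nabla h\|_\infty\le\kappa\sqrt d+o(1).
\]

Fix one of the quadruples. By Lemma \ref{lem:local}, we may work in a fixed large cube $(-R,R)^d$, with an error which is small uniformly in $k$, $\delta$ and the shifts. By Lemma \ref{lem:TV}, we may then replace $\mu_{h_\delta,a}$ by $\mu_{h,a}$. So we have to compare
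\[
X_\delta=\int f(x)\,\tilde f(\Phi^{R,h_\delta}_tx)\,d\mu_{h,a}(x)\qquad\text{and}\qquad X=\E\big[f(x_0)\tilde f(x^R_t)\big].
\]
Here $\Phi^{R,h_\delta}$ is the specular dynamics in the cube, and $x^R$ is the process with wall $h$ and law $\Sc_\kappa$.

Take two independent copies of $x^R$ on $[0,t]$. Let $\pi_k$ be the probability that two of their impacts lie over the same cube $J$, modulo the period lattice. By Proposition \ref{prop:norepeat}, $\pi_k\to0$ as $k\to\infty$.

The moment $\E X_\delta^2$ involves two independent initial states evolving with the same wall $h_\delta$. We couple these evolutions with the two copies of $x^R$. We use the same initial states, run the two evolutions one after the other, and sample each shift only when it is needed. Suppose that a centre crosses the graph of $h$ from above at a point $p$, over a cube $J$ whose shift has not been sampled. We then set
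\[
\theta_J=\omega-p'/\delta,
\]
where $\omega$ is the next mark of that sphere and $p'$ is reduced to $[0,L)^{d-1}$. All other shifts are sampled independently. Since $\omega$ is uniform and independent of the past, the shifts have the correct law and are independent of the initial states.

Now fix initial states and marks for which both copies of $x^R$ are regular, with impacts over the interiors of distinct cubes. We claim that the evolutions with wall $h_\delta$ converge to these copies as $\delta\to0$. This follows by induction on the collisions. At an impact on the wall, the crossing point $p$ and the incoming velocity converge, so for small $\delta$ the shift of the cube has not yet been sampled. Then
\[
\frac{h_\delta(p'+\delta y)-h(p')}\delta=\nabla h(p')\cdot y+\phi(y+\omega)+o(1),
\]
with an error that tends to zero locally in $C^1$. The triple is regular. So the centre returns to the graph of $h$ after a time $O(\delta)$, with a velocity converging to the one prescribed by $\Sc_\kappa$. The other collisions are transversal and depend continuously on the data. This proves the claim.

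It follows that the upper limits of $|\E X_\delta-X|$ and $|\E X_\delta^2-X^2|$ are at most $2\pi_k$. Hence
\[
\limsup_{\delta\to0}\E(X_\delta-X)^2\le6\pi_k.
\]
Choose $k$ large and then $\delta$ small. By Chebyshev's inequality, some realisation of $h_\delta$ gives the required bound on the covariances for all the quadruples at once. We take $\tilde h$ to be a mollification of this realisation at a small enough scale, and apply Lemma \ref{lem:cont}.
\end{proof}

\subsection{Weak mixing for a typical wall}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a sequence of observables $f_1,f_2,\dots$ which contains $1$, is closed under products, and generates the $\s$-algebra of configurations. Its span is dense in $L^2(\mu_{h,a})$ for all $h$ and $a$. Put
\[
c_k(h,a,t)=\max_{i,j\le k}|\Cov_{h,a}(t;f_i,f_j)|,\qquad A_k=[a_0/k,a_0],
\]
and define
\[
\mathcal G_k=\big\{h\in\mathcal W:\ \text{for every }a\in A_k\text{ there is }t\ge0\text{ with }c_k(h,a,t)<1/k\big\}.
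\]
By Lemma \ref{lem:cont}, $c_k$ is continuous in $(h,a)$. Since $A_k$ is compact, $\mathcal G_k$ is open.

We show that $\mathcal G_k$ is dense. Smooth peaked walls are dense in $\mathcal W$, so let $h$ be one, and let $\kappa>0$. By Lemma \ref{lem:rough} and Theorem \ref{mixing}, for each $a\in A_k$ there is a time $t_a$ with
\[
\max_{i,j\le k}|\Cov^\kappa_{h,a}(t_a;f_i,f_j)|<\frac1{3k}.
\]
By Lemmas \ref{lem:local} and \ref{lem:TV}, there are a neighbourhood $I_a$ of $a$ in $A_k$ and a number $\eps_a>0$ such that
\[
|c_k(\tilde h,a',t_a)-c_k(\tilde h,a,t_a)|<\frac1{3k}
\]
whenever $a'\in I_a$, $\|\tilde h-h\|_\infty<\eps_a$ and $\|\nabla\tilde h-\nabla h\|_\infty\le2\kappa\sqrt d$. Indeed, the two terms involve the same dynamics, and the two initial laws are close in total variation on a fixed large cube.

Cover $A_k$ by finitely many of the sets $I_a$. Apply Proposition \ref{prop:approx} to the corresponding quadruples $(a,t_a,f_i,f_j)$, with $\eps$ smaller than $\kappa$, $1/(3k)$ and each $\eps_a$. We obtain $\tilde h\in\mathcal G_k$ with $\|\tilde h-h\|_{C^1}\le3\kappa\sqrt d$. As $\kappa$ is arbitrary, $\mathcal G_k$ is dense.

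By Baire's theorem, $\mathcal G=\bigcap_k\mathcal G_k$ is a dense $G_\delta$ set. Let $h\in\mathcal G$ and $0<a\le a_0$. There are times $t_k$ with $c_k(h,a,t_k)\to0$. By density of the span of the $f_i$,
\[
\int\overline f\;f\circ\Phi_{t_k}\,d\mu_{h,a}\longrightarrow0
\]
for every $f\in L^2(\mu_{h,a})$ with mean zero. If $f$ is an eigenfunction of the flow, this integral has modulus $\|f\|_2^2$, so $f=0$. Hence the constants are the only eigenfunctions, and the flow is weakly mixing. The remaining assertions follow from ergodicity and Birkhoff's theorem.
\end{proof}

\end{document}
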